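\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[letterpaper,hmargin=1in,vmargin=1.25in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\AP}{A_{\Vert}}
\newcommand{\LP}{L_{\Vert}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bg}{\mathbf g}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Degenerate operators with transversally independent coefficients]{The regularity, Dirichlet and Kato problems for degenerate elliptic operators under doubling and a Poincar\'e inequality}
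\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the $L^p$ regularity problem, for some $p>1$, for real nonsymmetric $t$-independent operators whose ellipticity is governed by an $A_2$ weight. More generally, we solve both the Dirichlet and the regularity problem in $X\times(0,\infty)$, where $X$ is any complete unbounded doubling metric measure space with an $L^2$ Poincar\'e inequality. The proof uses the duality with the Poisson-Dirichlet problem of Pasquariello, Pipher and Ulmer. It also requires the Kato square root estimate on $X$, which we prove in this generality for all bounded complex elliptic coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns divergence form operators $L=D^*AD$ on the half space $\Omega=X\times(0,\infty)$, where $D=(\nabla,\partial_t)$. The matrix $A=A(x)$ is real and measurable, may be nonsymmetric, does not depend on $t$, and satisfies
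\begin{equation}\label{eq:ell}
\lambda_0|\xi|^2\le A(x)\xi\cdot\xi,\qquad |A(x)|\le\Lambda_0\qquad\text{for }\xi\in\R^{n+1}\text{ and a.e. }x\in X.
\end{equation}
The boundary $(X,\mu)$ is a \emph{PI space}: the measure is doubling and supports an $L^2$ Poincar\'e inequality (Definition~\ref{def:PI}). In the model case, $X=\R^n$ and $d\mu=w\,dx$ with $w\in A_2$, and $Lu=0$ is the degenerate equation
\begin{equation}\label{eq:model}
\mathrm{div}_{x,t}\big(w(x)A(x)\nabla_{x,t}u\big)=0\qquad\text{in }\R^{n+1}_+
\end{equation}
of Fabes, Kenig and Serapioni \cite{FKS}. Other examples are all $2$-admissible weights, including the quasiconformal weights of \cite{FKS}, which need not lie in $A_2$. Carnot groups and complete noncompact manifolds with nonnegative Ricci curvature are also PI spaces.

For $w=1$ and symmetric $A$, the Dirichlet and regularity problems are solvable in $L^2$ by the Rellich identity \cite{JK,KP}. Without symmetry, no fixed exponent works for all operators \cite{KKoPT}. Hofmann, Kenig, Mayboroda and Pipher solved the Dirichlet problem for large exponents \cite{HKMP1} and the regularity problem for exponents close to one \cite{HKMP2}. The corresponding statement for the Neumann problem is false \cite{Mo}.

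For $w\in A_2$, Auscher, Ros\'en and Rule \cite{ARR} developed the $L^2$ theory for special classes of matrices, such as Hermitian and block matrices. Hofmann, Le and Morris \cite{HLM} solved the Dirichlet problem for \eqref{eq:model} with general real $A$. To our knowledge, the regularity problem for \eqref{eq:model} has remained open, and so have both problems for general admissible weights. Our first main result settles these questions. The problems $(\mathrm D)_q$ and $(\mathrm R)_p$ are defined in Definition~\ref{def:bvp}.

\begin{thm}[Solvability of the Dirichlet and regularity problems]\label{thm:BVP}
Let $X$ be a PI space and let $A$ satisfy \eqref{eq:ell}.
\begin{enumerate}
\item[(i)] There is a structural constant $q_0\in(1,\infty)$ such that $(\mathrm D)_q^L$ and $(\mathrm D)_q^{L^*}$ are solvable for $q_0<q<\infty$.
\item[(ii)] If $1<p<\infty$ and $(\mathrm D)_{p'}^{L^*}$ is solvable, then $(\mathrm R)_p^L$ is solvable.
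\end{enumerate}
In particular, $(\mathrm R)_p^L$ is solvable for $1<p<q_0'$.
\end{thm}

The strategy for (ii) comes from the work of Pasquariello, Pipher and Ulmer \cite{PPU} on Euclidean operators with BMO antisymmetric part; see also \cite{U}. One subtracts from the solution the extension $e^{-t^2\LP}f$ of its data, where $\LP$ is the tangential part of $L$. The difference is tested against the solution $v$ of an adjoint Poisson-Dirichlet problem, as in \cite{MPT}. Area function bounds for the extension are then paired with square function and maximal function bounds for $v$. Since the method uses no layer potentials, it can be moved away from $\R^n$. We put it in the form of a single identity (Lemma~\ref{lem:ext}), which also yields (i).

The method does need the Kato estimate for $\LP$. This is known on $\R^n$ \cite{AHLMT}, for $A_2$ weights \cite{CR}, on Lie groups \cite{BEM}, and on manifolds under bounds on the Ricci curvature and the injectivity radius \cite{BM,AMR}. Those proofs compare a gradient with its averages, taken in coordinates or in a frame. Nothing of this kind is available on a PI space, or uniformly on a collapsing manifold. Our second main result shows that it is not needed.

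\begin{thm}[Kato square root estimate on PI spaces]\label{thm:Kato}
Let $X$ be a PI space. Let $\AP:X\to\C^{n\times n}$ be measurable, with $\mathrm{Re}\,\AP\xi\cdot\bar\xi\ge\lambda_0|\xi|^2$ and $|\AP|\le\Lambda_0$, and let $\LP=\nabla^*\AP\nabla$. Then $\LP^{1/2}$ has domain $W^{1,2}(X)$, and
\[\|\LP^{1/2}f\|_{L^2}\approx\|\nabla f\|_{L^2}\]
with structural constants.
\end{thm}

As in the $T(b)$ argument of \cite{AHLMT}, we use solutions as test functions. However, we do not ask them to span a fixed space of affine functions. We approximate $f$ by a finite list of solutions. Where the error stays at a constant size, we approximate the error by one more solution, which is then independent of the previous ones. The dimension bound of Colding and Minicozzi \cite{CM}, in the determinant form used by Kleiner \cite{K}, ends the process after boundedly many steps.

Section~\ref{sec:def} fixes notation, and Section~\ref{sec:prelim} lists standard estimates. Theorem~\ref{thm:Kato} is proved in Section~\ref{sec:Kato}. Section~\ref{sec:D} contains the square function bound and part (i) of Theorem~\ref{thm:BVP}, and Section~\ref{sec:R} contains part (ii). The area function bounds are proved in Appendix~\ref{sec:app}.

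\section{Definitions and notation}\label{sec:def}

\subsection{PI spaces and boundary value problems}
We write $|x-y|$ for the distance in $X$, $\Lip f(x)$ for the pointwise Lipschitz constant, and $f_B$ for the $\mu$-average of $f$ on $B$.

\begin{defin}[PI space]\label{def:PI}
A PI space is a complete unbounded metric space with a Borel measure $\mu$ such that, for all balls $B$ of radius $r$ and all Lipschitz $f$,
\[0<\mu(2B)\le C_\mu\mu(B)<\infty,\qquad \fint_B|f-f_B|\le C_Pr\Big(\fint_{C_PB}(\Lip f)^2\Big)^{1/2}.\]
\end{defin}

By \cite{Ch}, there are an integer $n$ and a linear map $f\mapsto\nabla f$ from locally Lipschitz functions to measurable $\R^n$-valued functions, which obeys the product and chain rules and satisfies $|\nabla f|\approx\Lip f$ a.e. We fix any such map. In the examples above it can be the usual or the horizontal gradient. It is closable in $L^2$, the closure has domain $W^{1,2}(X)$, and $\nabla f=0$ a.e.\ on each level set of $f$. A constant is \emph{structural} if it depends only on $n,\lambda_0,\Lambda_0,C_\mu,C_P$ and the constants in $|\nabla f|\approx\Lip f$. Implicit constants may also depend on the exponents involved.

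After a bi-Lipschitz change of metric, $X$ is geodesic. By \cite{KZ} and \cite{HaK}, there is then $p_0\in(1,2)$ such that
\begin{equation}\label{eq:P}
\Big(\fint_B|f-f_B|^2\Big)^{1/2}\lesssim r\Big(\fint_B|\nabla f|^{p_0}\Big)^{1/p_0}.
\end{equation}
Also $\mu(X)=\infty$, and $\|f\|_2\lesssim r\|\nabla f\|_2$ if $f$ is supported in a ball of radius $r$. Let $\cM$ be the uncentered maximal operator. The operator $\cM_0h=(\cM|h|^{p_0})^{1/p_0}$ is bounded on $L^q$ for $q\ge2$.

On $\Omega$ we use the measure $d\mu\,dt$, and we write
\[A=\begin{pmatrix}\AP&b\\ c&d\end{pmatrix},\qquad \cB(u,v)=\iint_\Omega ADu\cdot Dv.\]
Let $\dot W_0$ be the space of $v\in W^{1,2}_{\rm loc}(\Omega)$ with $Dv,v/t\in L^2(\Omega)$. Compactly supported Lipschitz functions are dense in it, and $\|v/t\|_2\le2\|Dv\|_2$ by Hardy's inequality. Fix a Lipschitz function $0\le\zeta\le1$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For $f\in\Lip_c(X)$, let $u_f$ be the solution of $Lu=0$ with $u_f-f(x)\zeta(t)\in\dot W_0$, given by the Lax-Milgram theorem. Set
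\[\cN(u)(x)=\sup_{|x-y|<4t}|u(y,t)|,\qquad \widetilde\cN(F)(x)=\sup_{t>0}\Big(\fint_{B(x,t)\times(t/2,t)}|F|^2\Big)^{1/2}.\]
A function $g\ge0$ is a Haj\l asz gradient of $f$ if $|f(x)-f(y)|\le|x-y|(g(x)+g(y))$ for a.e.\ $x,y$. The infimum of $\|g\|_p$ over such $g$ is $\|f\|_{\dot M^{1,p}}$.

\begin{defin}\label{def:bvp}
The problem $(\mathrm D)^L_q$ is solvable if $\|\cN(u_f)\|_q\le C\|f\|_q$ for all $f\in\Lip_c(X)$. The problem $(\mathrm R)^L_p$ is solvable if $\|\widetilde\cN(Du_f)\|_p\le C\|f\|_{\dot M^{1,p}}$ for all $f\in\Lip_c(X)$.
\end{defin}

The Haj\l asz norm is the natural one, because a constant multiple of $\widetilde\cN(Du_f)$ is itself a Haj\l asz gradient of $f$. On $\R^n$ with $w\in A_p$, it is comparable to $\|\nabla f\|_{L^p(w)}$.

\subsection{Cubes, trees and area functions}
We fix nested Borel partitions of $X$ into dyadic cubes $Q$ of side length $\ell(Q)=2^{-k}$, $k\in\mathbb Z$, with $B(x_Q,c_0\ell(Q))\subset Q\subset B(x_Q,\ell(Q))$; see \cite{HyK}. A cube carries its generation, and inclusions between cubes refer to the dyadic order. Put
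\[B_Q=B(x_Q,10\ell(Q)),\qquad W_Q=Q\times(\ell(Q)/2,\ell(Q)],\qquad Y_Q=(x_Q,\ell(Q)).\]
If $Q\subset S$, then $\lambda B_Q\subset\lambda B_S$ for all $\lambda\ge1$.

We call $Q\subset S$ \emph{deep in} $S$ if $4B_Q\subset S$. Subcubes of deep cubes are deep. Every $P\subset S$ contains a deep cube a fixed number of generations below it, namely the one containing $x_P$. So the measure of the cubes that are not deep decays geometrically with the generation, and
\begin{equation}\label{eq:deep}
\sum_{Q\subset S,\ Q\text{ not deep in }S}\mu(Q)\lesssim\mu(S).
\end{equation}

A \emph{tree} with top $R$ is a finite family $\cT\ni R$ of subcubes of $R$ such that $Q\in\cT$ and $Q\subset P\subset R$ imply $P\in\cT$. Suppose that $R\in\cS\subset\cT$. For $S\in\cS$, let $\ch(S)$ be the maximal cubes of $\cS$ strictly inside $S$, and let $\cT_S$ be the cubes of $\cT$ for which $S$ is the smallest cube of $\cS$ containing them. The trees $\cT_S$ partition $\cT$.

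For a sequence $s=(s_Q)$, set $\cA(s)=(\sum_Qs_Q^2 1_Q)^{1/2}$. We call $s$ a \emph{Carleson sequence} if $\sum_{Q\subset R}s_Q^2\mu(Q)\lesssim\mu(R)$ for all $R$.

\begin{lemma}\label{lem:tent}
Let $0<q<\infty$ and $0\le H\in L^q(X)$. Suppose that for all cubes $R$ and all $\lambda>0$,
\[\sum_{Q\subset R,\ Q\cap\{H<\lambda\}\ne\emptyset}s_Q^2\mu(Q)\lesssim\lambda^2\mu(R).\]
Then $\|\cA(s)\|_q\lesssim\|H\|_q$.
\end{lemma}

\begin{proof}
If $\inf_QH=0$, then $s_Q=0$. Let $\Sigma_k$ be the sum of $s_Q^21_Q$ over the cubes with $2^{k-1}\le\inf_QH<2^k$. These cubes lie in $O_k=\{H\ge2^{k-1}\}$. The dyadic Carleson lemma gives $\int\Sigma_k\phi\lesssim4^k\int_{O_k}\cM\phi$ for $\phi\ge0$. If $q\le2$, take $\phi=1$. H\"older's inequality gives $\int\Sigma_k^{q/2}\lesssim2^{kq}\mu(O_k)$, and we sum in $k$. If $q>2$, we have $\int\cA(s)^2\phi\lesssim\int H^2\cM\phi$, and we conclude by duality.
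\end{proof}

\section{Properties of solutions and of the semigroup}\label{sec:prelim}

\subsection{Estimates on $X$}
Let $\Delta=\nabla^*\nabla$. We use Caccioppoli's inequality freely. Together with \eqref{eq:P} and Gehring's lemma \cite[Chapter 3]{BB}, it gives Meyers' estimate: there is a structural $\delta>0$ such that
\begin{equation}\label{eq:Meyers}
\Big(\fint_{\frac34B}|\nabla h|^{2+\delta}\Big)^{\frac1{2+\delta}}\lesssim\frac1r\Big(\fint_B|h-h_B|^2\Big)^{1/2}+r\|\Delta h\|_{L^\infty(B)}.
\end{equation}

For real $\AP$, the kernel $p_s$ of $e^{-s\LP}$ has integral one and a Gaussian upper bound \cite{St}. By analyticity and Caccioppoli's inequality, for each $j\ge0$,
\begin{equation}\label{eq:Gauss}
|s^j\partial_s^jp_s(x,y)|+\sqrt s\Big(\fint_{B(y,\sqrt s)}|s^j\nabla\partial_s^jp_s(x,\cdot)|^2\Big)^{1/2}\lesssim\frac{e^{-|x-y|^2/Cs}}{\mu(B(x,\sqrt s))}.
\end{equation}

The wave equation for $\Delta$ has finite propagation speed \cite{Si}. Fix a real even Schwartz function $\Phi$ with $\Phi(0)=1$ and with $\hat\Phi$ supported so close to $0$ that $\Phi_k=\Phi(2^{-k}\sqrt\Delta)$ enlarges supports by at most $2^{-k}$. By the Gaussian bound for $\Delta$ and the spectral theorem,
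\begin{equation}\label{eq:Phi}
\|\Phi_kf\|_{L^\infty(B_Q)}\lesssim\mu(Q)^{-1/2}\|f\|_{L^2(2B_Q)}\qquad\text{if }\ell(Q)=2^{-k}.
\end{equation}

\subsection{Estimates on $\Omega$}
The measure $d\mu\,dt$ on $X\times\R$ is doubling, and $D$ satisfies a Poincar\'e inequality. So the De Giorgi-Nash-Moser theory applies to $L$ and $L^*$; see \cite{FKS,BB}. We use local boundedness (with $L^1$ averages and with bounded right hand sides), Harnack's inequality, the weak maximum principle and H\"older continuity at the boundary. As in \cite{CFMS}, these give the Carleson estimate: a solution $u\ge0$ in $B(x,4r)\times(0,4r)$ that vanishes on $t=0$ satisfies
\begin{equation}\label{eq:Carl}
u(y,t)\lesssim(t/r)^\vartheta u(x,r)\qquad\text{for }|x-y|<r,\ t\le r,
\end{equation}
with a structural $\vartheta>0$.

Elliptic measure is defined by $u_f(Y)=\int f\,d\omega^Y$. It has mass at most one, $Y\mapsto\omega^Y(E)$ is a solution for every Borel set $E$, and
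\begin{equation}\label{eq:Bour}
1-\omega^{(x,t)}(B(x,r))\lesssim(t/r)^\vartheta.
\end{equation}
In particular, $\omega^{Y_Q}(Q)\gtrsim1$ by Harnack's inequality.

\begin{lemma}\label{lem:pot}
Let $w_Q\in\dot W_0$ solve $Lw_Q=\ell(Q)^{-2}1_{W_Q}$. Then $0\le u_f(Y_Q)\,w_Q\lesssim u_f$ in $\Omega$ for every nonnegative $f\in\Lip_c(X)$.
\end{lemma}

\begin{proof}
The maximum principle gives $w_Q\ge0$. Testing the equation with $w_Q$ gives $\|w_Q/t\|_2^2\lesssim\mu(Q)/\ell(Q)$, so $w_Q\lesssim1$ on $W_Q$ by local boundedness. By Harnack's inequality, $\phi=(u_f(Y_Q)w_Q-Cu_f)_+$ vanishes on $W_Q$ for large $C$. As $\phi\in\dot W_0$, the two equations give $\cB(\phi,\phi)=0$. Hence $\phi=0$.
\end{proof}

\section{The square root estimate (Proof of Theorem \ref{thm:Kato})}\label{sec:Kato}

In this section $\AP$ is complex, $\fa(u,v)=\int\AP\nabla u\cdot\overline{\nabla v}$, and a \emph{solution} is a weak solution of $\LP u=0$ in an open subset of $X$. Define the seminorms
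\[|f|_Q=\frac1{\ell(Q)}\Big(\fint_{B_Q}|f-f_{B_Q}|^2\Big)^{1/2},\qquad\gamma_Q(f)=\inf\{|f-u|_Q:\ u\text{ is a solution in }B_Q\}.\]
By \eqref{eq:P},
\begin{equation}\label{eq:osc}
\gamma_Q(f)\le|f|_Q\lesssim\inf_Q\cM_0(1_{B_Q}\nabla f).
\end{equation}

\begin{prop}\label{prop:gamma}
For all $f\in W^{1,2}(X)$, we have $\sum_Q\gamma_Q(f)^2\mu(Q)\lesssim\|\nabla f\|_2^2$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:Kato}, assuming Proposition \ref{prop:gamma}]
Fix the generation of cubes of side length $\ell$, let $\ell/2<t\le\ell$, and put $\Gamma^2=\sum_{\ell(Q)=\ell}\gamma_Q(f)^2\mu(Q)$. Let $u_Q$ be the orthogonal projection of $f$ onto the solutions in $L^2(B_Q)$. Let $\varphi_Q$ be a partition of unity with $\varphi_Q$ supported in $B(x_Q,2\ell)$ and $|\nabla\varphi_Q|\lesssim1/\ell$. Then $\hat f=\sum\varphi_Qu_Q$ lies in $W^{1,2}(X)$, and $\|f-\hat f\|_2\lesssim t\Gamma$. The equations for the $u_Q$ give
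\[\fa(\hat f,v)=\sum_Q\int u_Q\AP\nabla\varphi_Q\cdot\overline{\nabla v}-\bar v\,\AP\nabla u_Q\cdot\nabla\varphi_Q.\]
Since $\sum\nabla\varphi_Q=0$, we may replace $u_Q$ by the solution $u_Q-u_P$ on each cube $P$ of side length $\ell$. Caccioppoli's inequality then gives $|\fa(\hat f,v)|\lesssim\Gamma(\|\nabla v\|_2+t^{-1}\|v\|_2)$.

Let $J_t=(1+t^2\LP)^{-1}$. The function $z=(1-J_t)\hat f$ satisfies $\|z\|_2^2+t^2\fa(z,z)=t^2\fa(\hat f,z)$, so $\|z\|_2\lesssim t\Gamma$. Therefore $\|(1-J_t)f\|_2\lesssim t\Gamma$, and Proposition~\ref{prop:gamma} yields
\[\int_0^\infty\|t\LP J_tf\|_2^2\,\frac{dt}t\lesssim\|\nabla f\|_2^2.\]
Injective maximal accretive operators satisfy quadratic estimates \cite{Mc}. So the left side is comparable to $\|\LP^{1/2}f\|_2^2$ for $f$ in the domain of $\LP$. By density, $\|\LP^{1/2}f\|_2\lesssim\|\nabla f\|_2$ on $W^{1,2}(X)$, and the same holds for $\LP^*$. Conversely, on the domain of $\LP$, which is a core for $\LP^{1/2}$,
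\[\lambda_0\|\nabla f\|_2^2\le|\langle\LP^{1/2}f,(\LP^*)^{1/2}f\rangle|\lesssim\|\LP^{1/2}f\|_2\|\nabla f\|_2.\qedhere\]
\end{proof}

\subsection{Main structure of the proof}
We use four lemmas, whose proofs are given in Section~\ref{sub:lemmas}.

\begin{lemma}[Lipschitz replacement]\label{lem:lip}
Let $\cT$ be a tree with top $R$, and let $|f|_Q\le1$ for all $Q\in\cT$. There is a $C$-Lipschitz function $\tilde f$ on $X$ with $\sum_{Q\in\cT}|f-\tilde f|_Q^2\mu(Q)\lesssim\mu(R)$.
\end{lemma}

\begin{lemma}[Approximation by solutions]\label{lem:corona}
Let $0<\varepsilon<1$, let $f$ be $1$-Lipschitz and let $R$ be a cube. There is a family $\cE\ni R$ of subcubes of $R$, with $\sum_{Q\in\cE}\mu(Q)\le C_\varepsilon\mu(R)$, that has the following property. For every tree $\cT'$ with top $R'\subset R$ and $\cT'\cap\cE=\emptyset$, there is a solution $u$ in $2B_{R'}$ such that
\[|f-u|_Q\le\varepsilon\quad\text{and}\quad\fint_{2B_Q}|\nabla u|^2\lesssim1\qquad\text{for all }Q\in\cT'.\]
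\end{lemma}

\begin{lemma}[Dimension bound]\label{lem:dim}
There is a structural integer $N$ with the following property. Let $\mathbf u=(u_1,\dots,u_N)$ be solutions in $2B_R$ with $\fint_{2B_R}|\nabla u_i|^2\le1$. If $Q\subset R$ and $|\xi\cdot\mathbf u|_Q\ge\eta|\xi|$ for all $\xi\in\C^N$, then $\ell(Q)\gtrsim\eta^2\ell(R)$.
\end{lemma}

\begin{lemma}[Upward jumps]\label{lem:jump}
Let $\cT$ be a tree with top $R$, and let $R\in\cS\subset\cT$. Let $\mathbf f$ be a vector of functions with $\fint_{2B_R}|\nabla\mathbf f|^2\le1$. For $S\in\cS$, let $f_S=\xi_S\cdot\mathbf f$, where $\xi_S$ is a constant vector with $|\xi_S|\le\Lambda$. Then for $K\ge1$,
\[\sum_{S\in\cS}\ \sum_{\substack{Q\in\ch(S)\\|f_S|_Q>K|f_S|_S}}|f_S|_Q^2\,\mu(Q)\lesssim K^{-\delta}\sum_{S\in\cS}|f_S|_S^2\,\mu(S)+\Lambda^2\mu(R).\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:gamma}]
Let $0<\eta\le1$. An \emph{$\eta$-frame of length $j$} on a tree $\cT$ with top $R$ is a vector $\mathbf u=(u_1,\dots,u_j)$ of solutions in $2B_R$ such that
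\[\fint_{2B_Q}|\nabla u_i|^2\le1,\qquad|\xi\cdot\mathbf u|_Q\ge\eta|\xi|\qquad\text{for }Q\in\cT,\ \xi\in\C^j.\]
We prove the following statement by downward induction on $j=N,\dots,0$.

\smallskip
$(\mathrm H_j)$ \emph{If $\cT$ has an $\eta$-frame of length $j$ and $f$ is $1$-Lipschitz, then}
\[\sum_{Q\in\cT}\gamma_Q(f)^2\mu(Q)\le C_j(\eta)\mu(R).\]

For $j=N$, Lemma~\ref{lem:dim} bounds the number of generations in $\cT$, and $\gamma_Q(f)\lesssim1$. Now let $j<N$ and assume $(\mathrm H_{j+1})$ for all $\eta$.

\textbf{Step 1: trees on which the error has constant size.}
Let $e_Q=\min_\xi|f-\xi\cdot\mathbf u|_Q$. The minimizer $\xi_Q$ is given by an orthogonal projection, so $|\xi_Q|\lesssim1/\eta$. Put $f_S=f-\xi_S\cdot\mathbf u$, so that $|f_S|_S=e_S$ and $e_Q\le|f_S|_Q$. We build $\cS$ starting from $R$. Given $S\in\cS$, let $\ch(S)$ consist of the maximal $Q\in\cT$, $Q\subsetneq S$, with
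\[e_Q<e_S/K\qquad\text{or}\qquad|f_S|_Q>Ke_S.\]
The sum $\Sigma=\sum_{S\in\cS}e_S^2\mu(S)$ is finite. We separate the top cube and the two kinds of stopping cubes, and apply Lemma~\ref{lem:jump} to a constant multiple of $(f,\mathbf u)$. This gives
\[\Sigma\le C\mu(R)+K^{-2}\Sigma+CK^{-\delta}\Sigma+C\eta^{-2}\mu(R).\]
For a large structural $K$, it follows that $\Sigma\lesssim\eta^{-2}\mu(R)$.

If $e_S=0$, then $\gamma_Q(f)=0$ on $\cT_S$. Otherwise put $g=f_S/(Ke_S)$. For $Q\in\cT_S$,
\begin{equation}\label{eq:g}
|g|_Q\le1,\qquad\min_\xi|g-\xi\cdot\mathbf u|_Q\ge K^{-2},\qquad\gamma_Q(f)=Ke_S\gamma_Q(g).
\end{equation}
In view of the bound for $\Sigma$, it remains to show that
\begin{equation}\label{eq:goal}
\sum_{Q\in\cT_S}\gamma_Q(g)^2\mu(Q)\le C(\eta)\mu(S).
\end{equation}

\textbf{Step 2: extending the frame.}
Let $\tilde g$ be given by Lemma~\ref{lem:lip} on $\cT_S$. It suffices to prove \eqref{eq:goal} for $\tilde g$. Let $\varepsilon=K^{-2}/4$, and let $\cE$ be the family that Lemma~\ref{lem:corona} provides, after normalization, for $\tilde g$, $S$ and accuracy $\varepsilon$. Add to $\cE$ the cubes of $\cT_S$ with $|g-\tilde g|_Q>\varepsilon$. By Lemma~\ref{lem:lip}, we still have $\sum_{\cE}\mu(Q)\lesssim\mu(S)$. Since $\gamma_Q(\tilde g)\lesssim1$, the cubes of $\cE$ contribute at most $C\mu(S)$.

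The family $\cT_S\setminus\cE$ splits into trees $\cT'$ whose tops $R'$ have their parents in $\cE$. Thus $\sum\mu(R')\lesssim\mu(S)$. For each $\cT'$ there is a solution $u_{j+1}$ with $|g-u_{j+1}|_Q\le2\varepsilon$ and $\fint_{2B_Q}|\nabla u_{j+1}|^2\lesssim1$ for $Q\in\cT'$. If $\nu=|\xi\cdot\mathbf u+\xi'u_{j+1}|_Q$, then \eqref{eq:g} gives
\[|\xi'|\le2K^2\nu,\qquad\eta|\xi|\le\nu+2|\xi'|.\]
So $(\mathbf u,u_{j+1}/C)$ is an $(\eta/C')$-frame of length $j+1$ on $\cT'$, with $C,C'$ structural. We apply $(\mathrm H_{j+1})$ to $\tilde g$ on each $\cT'$ and sum. This proves \eqref{eq:goal}, and hence $(\mathrm H_j)$.

\textbf{Step 3: Sobolev functions.}
The statement $(\mathrm H_0)$ applies to every tree. With Lemma~\ref{lem:lip}, it shows that
\begin{equation}\label{eq:H0}
\sum_{Q\in\cT}\gamma_Q(f)^2\mu(Q)\lesssim\max_{Q\in\cT}|f|_Q^2\ \mu(R)
\end{equation}
for every $f$ and every tree with top $R$. Let $f\in W^{1,2}(X)$. Then $|f|_P\to0$ as $P$ runs through the ancestors of a fixed cube. Consider the cubes $Q$ with $2^{k-1}<\max_{P\supset Q}|f|_P\le2^k$. The maximal ones are disjoint and, by \eqref{eq:osc}, lie in $\{\cM_0\nabla f\gtrsim2^k\}$. The cubes below a given maximal one form an increasing union of trees. Hence \eqref{eq:H0} gives
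\[\sum_Q\gamma_Q(f)^2\mu(Q)\lesssim\sum_k4^k\mu(\{\cM_0\nabla f\gtrsim2^k\})\lesssim\|\nabla f\|_2^2.\qedhere\]
\end{proof}

\subsection{Proofs of the four lemmas}\label{sub:lemmas}

\begin{proof}[Proof of Lemma \ref{lem:lip}]
We may assume that $f$ is real. Let $Q,P\in\cT$ and $r=|x_Q-x_P|+\ell(Q)+\ell(P)$. Telescoping up to their ancestors of side length about $\min(r,\ell(R))$ gives $|f_{B_Q}-f_{B_P}|\le C_1r$. Therefore
\[\tilde f(y)=\min_{P\in\cT}\big(f_{B_P}+C_1|y-x_P|+C_1\ell(P)\big)\]
is $C_1$-Lipschitz, and $|\tilde f-f_{B_Q}|\lesssim\ell(Q)$ on $B_Q$ for every $Q\in\cT$.

For $y\in B_R$, let $Q(y)$ be a smallest cube $Q\in\cT$ with $y\in B_Q$. Let $\partial\cT$ be the set of cubes that occur in this way. Summing a geometric series gives
\[\sum_{Q\in\cT}|f-\tilde f|_Q^2\mu(Q)\lesssim\int_{B_R}\frac{|f-\tilde f|^2(y)}{\ell(Q(y))^2}\,d\mu(y)\lesssim\sum_{Q\in\partial\cT}\mu(Q).\]
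The function $\rho(y)=\min_{P\in\cT}(|y-x_P|+\ell(P))$ is $1$-Lipschitz. If $Q=Q(y)$, then $\ell(Q)\le\rho(y)\le11\ell(Q)$. Indeed, a cube $P\in\cT$ smaller than $Q$ lies in a cube $P'\in\cT$ of side length $\ell(Q)/2$, and $y\notin B_{P'}$. Choose one such point $y$ for each $Q\in\partial\cT$. On $B(y,\ell(Q)/2)$ we have $\rho\approx\ell(Q)$, so these balls have bounded overlap. They lie in $2B_R$, whence $\sum_{\partial\cT}\mu(Q)\lesssim\mu(R)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:corona}]
Let $|\cdot|_Q^*$ be defined as $|\cdot|_Q$, with $4B_Q$ in place of $B_Q$. Choose $\varepsilon'\approx\varepsilon$ so that $|z|_Q^*\le\varepsilon'$ implies $|z|_Q\le\varepsilon$. For a cube $S$ with interior $S^\circ$, let $z_S\in W_0^{1,2}(S^\circ)$ solve $\LP z_S=\LP f$ in $S^\circ$. Then
\begin{equation}\label{eq:z}
\ell(S)^{-2}\|z_S\|_2^2+\|\nabla z_S\|_2^2\lesssim\mu(S).
\end{equation}
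Let $\cS_0=\{R\}$. For each $S\in\cS_i$, put into $\cS_{i+1}$ the maximal cubes $Q$ that are deep in $S$ and have $|z_S|_Q^*>\varepsilon'$. Let
\[z_i=\sum_{S\in\cS_i}z_S,\qquad\mu_i=\sum_{S\in\cS_i}\mu(S).\]
The closed spans $V_i$ of the spaces $W_0^{1,2}(S^\circ)$, $S\in\cS_i$, decrease with $i$. Moreover $z_i\in V_i$, and $\fa(f-z_i,\phi)=0$ for $\phi\in V_i$. It follows that
\[\fa(f-z_j,z_i)=\begin{cases}\fa(z_i-z_j,z_i-z_j)&\text{if }i<j,\\0&\text{if }i\ge j.\end{cases}\]
The matrix $(1/(j-i))_{i\ne j}$ has norm at most $\pi$ by Hilbert's inequality. Using it for sequences with values in $L^2(R)$, we obtain for every $m$
\begin{equation}\label{eq:Hilbert}
\sum_{0\le i<j\le m}\frac{\|\nabla(z_i-z_j)\|_2^2}{j-i}\lesssim\Big|\sum_{\substack{0\le i,j\le m\\ i\ne j}}\frac{\fa(f-z_j,z_i)}{j-i}\Big|\lesssim m\,\mu(R).
\end{equation}

Next we claim that there is $k=k(\varepsilon)$ such that
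\begin{equation}\label{eq:lower}
\|\nabla(z_i-z_j)\|_2^2\gtrsim\varepsilon^2\mu_{i+1}\qquad\text{if }j-i\ge k.
\end{equation}
Call $Q\in\cS_{i+1}$ \emph{dominant} if no larger cube of $\cS_{i+1}$ meets $4B_Q$. Starting from any cube of $\cS_{i+1}$, pass repeatedly to such a larger cube. The side lengths at least double at each step, so the starting cube lies in $CB_Q$ for a dominant $Q$. Hence the dominant cubes have total measure $\gtrsim\mu_{i+1}$.

Let $Q$ be dominant. The cubes of $\cS_j$ that meet $4B_Q$ have side length at most $2^{i+1-j}\ell(Q)$. So \eqref{eq:z} gives $|z_j|_Q^*\le C2^{i-j}\le\varepsilon'/2$ if $k$ is large. On the other hand $|z_i|_Q^*>\varepsilon'$, because $Q$ is deep in the cube of $\cS_i$ containing it. By \eqref{eq:P}, $\cM_0\nabla(z_i-z_j)\gtrsim\varepsilon$ on $Q$. This proves \eqref{eq:lower}.

As $\mu_i$ is nonincreasing, \eqref{eq:Hilbert} and \eqref{eq:lower} give $\varepsilon^2\mu_m\log(m/2k)\lesssim\mu(R)$. So $\mu_m\le\mu(R)/2$ for some $m=m(\varepsilon)$. The same applies with any stopping cube in place of $R$, and thus $\sum_i\mu_i\le2m\mu(R)$.

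Let $\cE$ consist of the cubes $Q\subset S$ that are not deep in $S$, for some $S\in\bigcup_i\cS_i$. It contains all stopping cubes, and the packing bound follows from \eqref{eq:deep}. Let $\cT'$ avoid $\cE$, and let $S$ be the smallest stopping cube containing its top. Every $Q\in\cT'$ is deep in $S$ and lies in no smaller stopping cube. Hence $|z_S|_Q^*\le\varepsilon'$. We take $u=f-z_S$, and the gradient bound follows from Caccioppoli's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dim}]
This is the argument of \cite{CM,K}. For $r\le10\ell(R)$, let $G(r)$ be the Gram matrix of $\nabla u_1,\dots,\nabla u_N$ in $L^2(B(x_Q,r))$. For small $\sigma$, cover $B(x_Q,3r/4)$ by at most $N_\sigma$ balls of radius $\sigma r$, centered in it and with structurally bounded overlap. If $u=\xi\cdot\mathbf u$ has mean zero on each of them, then the Caccioppoli and Poincar\'e inequalities give
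\[\int_{B(x_Q,r/2)}|\nabla u|^2\le(C\sigma)^2\int_{B(x_Q,r)}|\nabla u|^2.\]
Fix $\sigma$ with $C\sigma\le1/(2C_\mu)$, and let $N=2N_\sigma$. Then $G(r/2)\le G(r)$, and $G(r/2)\le(2C_\mu)^{-2}G(r)$ on a subspace of dimension at least $N/2$. By the min-max principle, $\det G(r/2)\le(2C_\mu)^{-N}\det G(r)$. If $\ell(Q)=2^{-k}\ell(R)$, we conclude that
\[\eta^2C_\mu^{-k}\mu(R)\lesssim\eta^2\mu(Q)\lesssim\big(\det G(10\ell(Q))\big)^{1/N}\lesssim(2C_\mu)^{-k}\mu(R).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:jump}]
We may take $\Lambda=1$. Only the values of $\mathbf f$ on $B_R$ matter, and only up to a constant. After subtracting the mean and cutting off, we may thus assume that $\mathbf f\in W^{1,2}(X)$ and $\|\nabla\mathbf f\|_2^2\lesssim\mu(R)$.

\textbf{Step 1: a decomposition adapted to $\Delta$.}
For $\ell(P)=2^{-k}$, set
\[\psi_Pf=(\Phi_{k+1}+\Phi_k)\big[1_P(\Phi_{k+1}-\Phi_k)f\big],\qquad a_P=2^k\|(\Phi_{k+1}-\Phi_k)\mathbf f\|_{L^2(P)}.\]
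Then $\psi_Pf$ vanishes outside $B(x_P,3\ell(P))$, and $f=\Phi_k^2f+\sum_{\ell(P)\le2^{-k}}\psi_Pf$ in $L^2$. For $\ell(Q)=2^{-k}$, set also
\[\tilde a_Q^2=4^{-k}\|\Delta\Phi_k\mathbf f\|_{L^2(2B_Q)}^2+\sum_{P\subset2B_Q,\ \ell(P)\le\ell(Q)}\frac{\ell(P)}{\ell(Q)}a_P^2.\]
The functions $(\Phi(s/2)-\Phi(s))/s$ and $s\Phi(s)$ are $O(\min(s,1/s))$. Since $\|\nabla f\|_2=\|\Delta^{1/2}f\|_2$, the spectral theorem and duality give
\begin{equation}\label{eq:frame}
\sum_Q(a_Q^2+\tilde a_Q^2)\lesssim\mu(R),\qquad\Big\|\nabla\sum_{P\in\cF}\psi_Pf_S\Big\|_2^2\lesssim\sum_{P\in\cF}a_P^2
\end{equation}
for every family $\cF$ of cubes. Summing $L^2$ norms one generation at a time, we also get
\begin{equation}\label{eq:small}
\Big|\sum_{P\in\cF,\ \ell(P)\le\ell(Q)}\psi_Pf_S\Big|_Q\lesssim\tilde a_Q\,\mu(Q)^{-1/2}.
\end{equation}

\textbf{Step 2: the scales below $S$.}
For $S\in\cS$ with $\ell(S)=2^{-k}$, let $h_S=\Phi_k^2f_S$. Let $\cF_S$ consist of the cubes $P$ such that $P\subset2B_{Q'}$ and $\ell(P)=\ell(Q')$ for some $Q'\in\cT_S$. Each $P$ belongs to boundedly many of the families $\cF_S$. Put $G_S=\sum_{P\in\cF_S}\psi_Pf_S$.

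Let $Q\in\ch(S)$. If $\ell(Q)<\ell(P)\le\ell(S)$ and $\psi_Pf_S$ does not vanish on $B_Q$, then $P\in\cF_S$. So \eqref{eq:small} gives
\[|f_S-h_S|_Q\lesssim|G_S|_Q+\tilde a_Q\,\mu(Q)^{-1/2}.\]
The cubes of $\ch(S)$ are disjoint, so \eqref{eq:osc} and \eqref{eq:frame} imply
\begin{equation}\label{eq:rest}
\sum_{S\in\cS}\sum_{Q\in\ch(S)}|f_S-h_S|_Q^2\mu(Q)\lesssim\sum_{S\in\cS}\|\nabla G_S\|_2^2+\sum_Q\tilde a_Q^2\lesssim\mu(R).
\end{equation}

\textbf{Step 3: the smooth part.}
Let $e_S=|f_S|_S$ and $m_S=e_S+\tilde a_S\mu(S)^{-1/2}$. By \eqref{eq:small} and \eqref{eq:Phi},
\[|h_S|_S+\ell(S)\|\Delta h_S\|_{L^\infty(B_S)}\lesssim m_S.\]
Since $B_Q\subset\frac34B_S$ for $Q\in\ch(S)$, \eqref{eq:osc} and \eqref{eq:Meyers} give
\begin{equation}\label{eq:hS}
\sum_{Q\in\ch(S)}|h_S|_Q^{2+\delta}\mu(Q)\lesssim m_S^{2+\delta}\mu(S).
\end{equation}
Consider now the cubes $Q\in\ch(S)$ with $|f_S|_Q>Ke_S$. Those with $|f_S|_Q\le2|f_S-h_S|_Q$ are controlled by \eqref{eq:rest}. The others satisfy $2|h_S|_Q>|f_S|_Q>Ke_S$. If $m_S\le2e_S$, then \eqref{eq:hS} bounds their contribution by $CK^{-\delta}e_S^2\mu(S)$. If $m_S>2e_S$, then \eqref{eq:hS} and H\"older's inequality bound it by $Cm_S^2\mu(S)\lesssim\tilde a_S^2$. Summing over $S$ finishes the proof.
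\end{proof}

\section{Solvability of the Dirichlet problem}\label{sec:D}

From now on $A$ is real. Everything we prove for $L$ also holds for $L^*$.

\subsection{The adapted extension}
For a bounded vector field $\bg$ on $X$, define
\[\Theta_t\bg(x)=te^{-t^2\LP}\nabla^*\bg(x)=t\int\nabla_yp_{t^2}(x,y)\cdot\bg(y)\,d\mu(y),\qquad Z_t\bg=2\int_0^t\Theta_s\bg\,ds.\]
Then $Z_t\bg\in W^{1,2}_{\rm loc}(X)$, and
\begin{gather}
\LP Z_t\bg=\nabla^*\bg-t^{-1}\Theta_t\bg,\label{eq:Zeq}\\
|\Theta_t\bg|+t^{-1}|Z_t\bg|+\Big(\fint_{B(x,t)}|\nabla Z_t\bg|^2\Big)^{1/2}\lesssim\|\bg\|_\infty.\label{eq:Zbd}
\end{gather}
For compactly supported $\bg$, this follows from the functional calculus, \eqref{eq:Gauss} and Caccioppoli's inequality. The general case follows by truncation. Fix a structural $\kappa\in(0,1)$ with $|Z_{\kappa t}b|\le t/2$, and set
\[\beta_Q(\bg)=\sup\big\{|\Theta_t\bg(y)|+t^2|\LP\Theta_t\bg(y)|:\ y\in B_Q,\ \kappa\ell(Q)/2\le t\le\ell(Q)\big\}.\]
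The next proposition is derived from Theorem~\ref{thm:Kato} in Appendix~\ref{sec:app}.

\begin{prop}\label{prop:area}
\begin{enumerate}
\item[(a)] For all cubes $R$, $\sum_{Q\subset R}\beta_Q(\bg)^2\mu(Q)\lesssim\|\bg\|_\infty^2\mu(R)$.
\item[(b)] For $1<p<\infty$ and $f\in\Lip_c(X)$, $\|\cA(\beta(\AP\nabla f))\|_p\lesssim\|f\|_{\dot M^{1,p}}$.
\end{enumerate}
\end{prop}

\begin{lemma}\label{lem:ext}
There is a Carleson sequence $(\alpha_Q)$ with the following property. Let $\bg$ be bounded and $z(x,t)=Z_{\kappa t}\bg(x)$. There are a vector field $V$ and a function $\varrho$ such that
\begin{equation}\label{eq:ext}
\iint\bg\cdot\nabla v-\cB(z,v)=\iint V\cdot Dv+\varrho v
\end{equation}
for all compactly supported $v\in W^{1,2}(\Omega)$, and
\[\Big(\fint_{W_Q}|V|^2\Big)^{1/2}\lesssim\beta_Q(\bg),\qquad\Big(\fint_{W_Q}|t\varrho|^2\Big)^{1/2}\lesssim\alpha_Q\beta_Q(\bg).\]
\end{lemma}

\begin{proof}
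By density, we may assume that $v$ is Lipschitz, and smooth in $t$. Let $H=\partial_tz=2\kappa\Theta_{\kappa t}\bg$. The left side of \eqref{eq:ext} equals
\[\iint(\bg-\AP\nabla z)\cdot\nabla v-\iint H(b\cdot\nabla v+d\,\partial_tv)-\iint c\cdot\nabla z\,\partial_tv=:I_1+I_2+I_3.\]
The term $I_2$ already has the required form. In $I_1$ we insert $1=\partial_tt$, integrate by parts and use \eqref{eq:Zeq}:
\[I_1=\iint t\AP\nabla H\cdot\nabla v-\frac1{2\kappa^2}\iint H\,\partial_tv.\]
Since $c$ does not depend on $t$,
\[I_3=\iint v\,c\cdot\nabla H=\iint c\cdot\nabla(vH)-\iint H\,c\cdot\nabla v.\]
Let $\theta$ and $\chi$ be the functions $\Theta_tc$ and $Z_tc$ formed with $\LP^*$ in place of $\LP$. For fixed $t$, equation \eqref{eq:Zeq} for $\chi$ and the product rule give
\begin{align*}
\int c\cdot\nabla(vH)&=\int\AP\nabla(vH)\cdot\nabla\chi+\int t^{-1}\theta vH\\
&=\int\big(H\AP^T\nabla\chi-\chi\AP\nabla H\big)\cdot\nabla v+\int\big(\chi\LP H+t^{-1}\theta H\big)v.
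\end{align*}
Hence \eqref{eq:ext} holds with
\[|V|\lesssim|H|(1+|\nabla\chi|)+t|\nabla H|,\qquad\varrho=\chi\LP H+t^{-1}\theta H.\]
The bound for $V$ follows from \eqref{eq:Zbd} and Caccioppoli's inequality for $H(\cdot,t)$. The bound for $\varrho$ holds with $\alpha_Q^2=\fint_{W_Q}(\theta^2+\chi^2/t^2)$. This is a Carleson sequence by Proposition~\ref{prop:area}(a) for $\LP^*$ and Hardy's inequality in $t$.
\end{proof}

We use the lemma twice. Here we take $\bg=b$. Since $\cB(t,v)=\iint b\cdot\nabla v$, the function $\tau=t-Z_{\kappa t}b$ satisfies
\begin{equation}\label{eq:tau}
\frac t2\le\tau\le2t,\qquad\fint_{W_Q}|D\tau|^2\lesssim1,\qquad\cB(\tau,v)=\iint V_0\cdot Dv+\varrho_0v.
\end{equation}
Moreover, $(|V_0|^2/t+|\varrho_0|)\,d\mu\,dt$ is a Carleson measure. The function $\tau$ is a version of the adapted transversal variable of \cite{HKMP1}.

\subsection{Square function bound}
The following estimate is the counterpart of \cite[Theorem 1.1]{PPU}. In the proof, $\tau$ replaces the Green's function, so nothing needs to be assumed about elliptic measure. Set
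\[s_Q(v)=\ell(Q)\Big(\fint_{W_Q}|Dv|^2\Big)^{1/2},\qquad h_Q=\ell(Q)^2\|h\|_{L^\infty(W_Q)},\qquad Th=\sum_Qh_Q1_{2B_Q}.\]

\begin{prop}\label{prop:S}
Let $L^*v=h$ in $\Omega$, with $h$ locally bounded. Let $\lambda>0$ and $E=\{\cM(\cN v+Th)<\lambda\}$. Then for every cube $R$,
\begin{equation}\label{eq:Sloc}
\sum_{Q\subset R,\ Q\cap E\ne\emptyset}s_Q(v)^2\mu(Q)\lesssim\lambda^2\mu(R).
\end{equation}
Consequently, $\|\cA(s(v))\|_q\lesssim\|\cN v\|_q+\|Th\|_q$ for $1<q<\infty$.
\end{prop}

\begin{proof}
Assume that $E\cap R\ne\emptyset$. For small $\varepsilon>0$, let
\[\psi(x,t)=\zeta\Big(\frac{\dist(x,E\cap R)}{10t}\Big)\,\zeta\Big(\frac t{\ell(R)}\Big)\Big(1-\zeta\Big(\frac t\varepsilon\Big)\Big).\]
Then $|D\psi|\lesssim1/t$, and $\psi=1$ on $W_Q$ for all cubes in \eqref{eq:Sloc} with $\ell(Q)>4\varepsilon$. If $W_Q$ meets the support of $\psi$, then $Q\subset CB_R$ and $\dist(Q,E)\lesssim\ell(Q)$. So $|v|\le\fint_Q\cN v\lesssim\lambda$ on $W_Q$.

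Let $\cF$ be the family of cubes for which $D\psi$ does not vanish on $W_Q$. For $Q\in\cF$, either $\ell(Q)\approx\varepsilon$, or $\ell(Q)\approx\ell(R)$, or $\dist(\cdot,E\cap R)\approx\ell(Q)$ on $Q$. Hence $\sum_{\cF}\mu(Q)\lesssim\mu(R)$.

The product rule gives
\[\iint\tau\psi^2ADv\cdot Dv=\cB(v\tau\psi^2,v)-\tfrac12\cB(\tau,v^2\psi^2)+\iint\Big(\tfrac12v^2AD\tau\cdot D\psi^2-v\tau AD\psi^2\cdot Dv\Big).\]
We use the equation for $v$ in the first term and \eqref{eq:tau} in the second. After absorbing the terms that contain $Dv$, we are left with
\[\iint t\psi^2|Dv|^2\lesssim\lambda\iint t\psi^2|h|+\lambda^2\iint\psi^2\Big(\frac{|V_0|^2}t+|\varrho_0|\Big)+\lambda^2\sum_{Q\in\cF}\iint_{W_Q}\frac{1+|D\tau|}t.\]
The first term is at most $C\lambda\int_{CB_R}Th\lesssim\lambda^2\mu(R)$. The other two are at most $C\lambda^2\mu(R)$, by the Carleson condition and the bound for $\cF$. Letting $\varepsilon\to0$ proves \eqref{eq:Sloc}. The $L^q$ estimate follows from Lemma~\ref{lem:tent}.
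\end{proof}

Taking $h=0$ and exchanging $L$ and $L^*$, we see that bounded solutions of $Lu=0$ satisfy
\begin{equation}\label{eq:CME}
\int_0^r\int_{B(x,r)}t|Du|^2\,d\mu\,dt\lesssim\|u\|_\infty^2\,\mu(B(x,r)).
\end{equation}

\subsection{Proof of Theorem \ref{thm:BVP}(i)}
We pass from \eqref{eq:CME} to solvability by the arguments of \cite{CFMS} and \cite{KKiPT}, which we reproduce in the present setting.

\textbf{Step 1: change of pole.}
Fix a cube $R_0$. Let $W=W_{R_1}$, where $R_1\supset R_0$ has side length $2^{10}\ell(R_0)$, and let $\omega=\fint_W\omega^Y$. By Harnack's inequality, $\omega\approx\omega^{Y_{R_0}}$. Let $G\in\dot W_0$ solve $\cB(\phi,G)=\fint_W\phi$ for all $\phi\in\dot W_0$. Then $G\ge0$.

Let $Q\subset R_0$. Take a Lipschitz function $\Psi\ge0$, equal to $1$ on $B_Q\times\{0\}$ and supported in $2B_Q\times[0,\ell(Q))$, with $|D\Psi|\lesssim1/\ell(Q)$. By the boundary Caccioppoli inequality and \eqref{eq:Carl},
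\[\omega(B_Q)\le\cB(u_{\Psi(\cdot,0)}-\Psi,G)=-\cB(\Psi,G)\lesssim G(Y_Q)\frac{\mu(Q)}{\ell(Q)}\approx\cB(w_Q,G)=\fint_Ww_Q.\]
Lemma~\ref{lem:pot} now gives
\begin{equation}\label{eq:pole}
\omega^{Y_Q}(E)\,\omega(B_Q)\lesssim\omega(E)\qquad\text{for all Borel sets }E.
\end{equation}
With $E=Q$, this shows that $\omega$ is dyadically doubling in $R_0$.

\textbf{Step 2: the $A_\infty$ property.}
Let $\varepsilon$ be small, let $R\subset R_0$, and let $E\subset R$ satisfy $\omega(E)<\varepsilon^k\omega(R)$. We claim that $(k-1)\mu(E)\lesssim\mu(R)$. By outer regularity, we may assume that $E$ is a union of cubes. For $0\le j<k$, let $\cF_j$ be the maximal cubes $Q\subset R$ with $\omega(E\cap Q)>\varepsilon^{k-j}\omega(Q)$, and let $O_j$ be their union. Then $O_0\supset O_1\supset\dots\supset E$. By maximality and doubling,
\[\omega(O_{j+1}\cap Q)\lesssim\varepsilon\,\omega(Q)\qquad\text{for }Q\in\cF_j,\ j\le k-2.\]
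In particular, no cube belongs to two of the families $\cF_j$.

In each such $Q$, choose two distinct subcubes $Q^\pm$ a fixed number of generations below $Q$. By \eqref{eq:Bour}, there is a small structural $\sigma$ such that the points $Y^\pm=(x_{Q^\pm},\sigma\ell(Q))$ satisfy $\omega^{Y^\pm}(Q^\pm)\ge\frac9{10}$. By \eqref{eq:pole} and Harnack's inequality, we can fix $\varepsilon$ so that $\omega^{Y^\pm}(O_{j+1}\cap Q)\le\frac1{10}$. Let
\[U=\bigcup_{j\le k-2}\ \bigcup_{Q\in\cF_j}Q^+\setminus O_{j+1},\qquad u(Y)=\omega^Y(U).\]
For $Q\in\cF_j$ we have $U\cap Q^-\subset O_{j+1}$. Hence $u(Y^+)\ge\frac45$ and $u(Y^-)\le\frac15$. Local boundedness and the Poincar\'e inequality give
\[\int_{\sigma\ell(Q)/2}^{\ell(Q)}\int_{B_Q}t|Du|^2\,d\mu\,dt\gtrsim\mu(Q).\]
These regions have bounded overlap, so \eqref{eq:CME} gives $\sum_{j\le k-2}\mu(O_j)\lesssim\mu(R)$. This proves the claim.

For a structural $k$, the inequality $\omega(E)<\varepsilon^k\omega(R)$ thus implies $\mu(E)\le\mu(R)/2$. For dyadically doubling measures this is the $A_\infty$ condition, and it gives a reverse H\"older inequality for $d\omega/d\mu$ on $R_0$ \cite{CF}. So there is a structural $q_0$ with
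\begin{equation}\label{eq:RH}
\int_{R_0}|f|\,d\omega^{Y_{R_0}}\lesssim\Big(\fint_{R_0}|f|^{q_0}\Big)^{1/q_0}.
\end{equation}

\textbf{Step 3: the maximal function.}
Split $f$ over the dyadic annuli around a point $y$. By \eqref{eq:Carl}, Harnack's inequality and \eqref{eq:RH}, for $|x-y|<4t$,
\[|u_f(y,t)|\lesssim\sum_{j\ge0}2^{-j\vartheta}\int_{B(y,2^{j+3}t)}|f|\,d\omega^{(y,2^jt)}\lesssim\big(\cM|f|^{q_0}(x)\big)^{1/q_0}.\]
Hence $(\mathrm D)_q^L$ is solvable for $q>q_0$.\qed

\section{Solvability of the regularity problem (Proof of Theorem \ref{thm:BVP}(ii))}\label{sec:R}

In this section, constants may also depend on the constant in $(\mathrm D)^{L^*}_{p'}$. Let $f\in\Lip_c(X)$, let $g\in L^p$ be a Haj\l asz gradient of $f$, and let $u=u_f$. Since $f$ is continuous, averaging the Haj\l asz inequality over small balls around $x$ gives
\begin{equation}\label{eq:Haj}
|f(x)-f(y)|\le|x-y|\,(\cM g(x)+g(y))\qquad\text{for every }x\text{ and a.e. }y.
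\end{equation}

\textbf{Step 1: the extension.}
Put $\bg=\AP\nabla f$, $\beta_Q=\beta_Q(\bg)$ and
\[F(\cdot,t)=e^{-\kappa^2t^2\LP}f=f-Z_{\kappa t}\bg.\]
By Theorem~\ref{thm:Kato} and analyticity,
\[\|DF(\cdot,t)\|_2+t^{-1}\|F(\cdot,t)-f\|_2\lesssim\min(\|\nabla f\|_2,\ t^{-1}\|f\|_2).\]
Hence $u-F\in\dot W_0$. For compactly supported $v$ we have $\cB(f,v)=\iint\bg\cdot\nabla v$, so Lemma~\ref{lem:ext} gives
\begin{equation}\label{eq:BF}
\cB(F,v)=\iint V\cdot Dv+\varrho v.
\end{equation}
The sum $\sum_Q\ell(Q)\beta_Q^2\mu(Q)$ is finite. For small cubes this follows from Proposition~\ref{prop:area}(b) with exponent $2$. For large cubes it follows from the bound $\beta_Q\lesssim\ell(Q)^{-1}\inf_Q\cM f$, a consequence of \eqref{eq:Gauss}. Therefore $V,t\varrho\in L^2(\Omega)$, and \eqref{eq:BF} holds for all $v\in\dot W_0$.

By \eqref{eq:Gauss} and \eqref{eq:Haj}, $|F(y,t)-f(x)|\lesssim t\cM g(x)$ whenever $|x-y|\lesssim t$. Caccioppoli's inequality and local boundedness, applied to $u-f(x)$, then give
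\[\widetilde\cN(Du)\lesssim\cM g+\sup_Qy_Q1_{CB_Q},\qquad y_Q=\frac1{\ell(Q)}\fint_{W_Q}|u-F|.\]
Since $\sup_Qy_Q1_{CB_Q}\lesssim\cM(\sup_Qy_Q1_Q)$, it suffices to prove that $\|\max_{Q\in\cF}y_Q1_Q\|_p\lesssim\|g\|_p$ for every finite family $\cF$.

\textbf{Step 2: the Poisson-Dirichlet problem.}
Choose disjoint sets $E_Q\subset Q$ with $\max_{\cF}y_Q1_Q=\sum_{\cF}y_Q1_{E_Q}$. By duality, there is $\phi\ge0$ with $\|\phi\|_{p'}=1$ and
\[\Big\|\max_{Q\in\cF}y_Q1_Q\Big\|_p=\iint(u-F)h,\qquad h=\mathrm{sgn}(u-F)\sum_{Q\in\cF}\frac{2\int_{E_Q}\phi}{\ell(Q)^2\mu(Q)}1_{W_Q}.\]
For $\varphi\ge0$ we have $\int\varphi\,Th\lesssim\int\phi\,\cM\varphi$. Hence $\|Th\|_{p'}\lesssim1$.

Let $v\in\dot W_0$ solve $L^*v=h$. The bound for $\cN v$ is of the kind proved in \cite{MPT}, and in \cite{Ma} for weighted equations. Here it follows from Lemma~\ref{lem:pot}. Take Lipschitz functions $1_{B_Q}\le\varphi_Q\le1_{2B_Q}$, and let $u^*$ be the solution of $L^*u^*=0$ with data $\sum h_Q\varphi_Q\le Th$. Let $w_Q^*$ be the potentials of Lemma~\ref{lem:pot} for $L^*$. That lemma and the maximum principle give
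\[|v|\le\sum_Qh_Qw_Q^*\lesssim u^*.\]
By $(\mathrm D)_{p'}^{L^*}$ and Proposition~\ref{prop:S},
\begin{equation}\label{eq:v}
\|\cN v\|_{p'}+\|\cA(s(v))\|_{p'}\lesssim1.
\end{equation}

\textbf{Step 3: the pairing.}
Let $n_Q=\alpha_Q\sup_{W_Q}|v|$. As $(\alpha_Q)$ is a Carleson sequence, Lemma~\ref{lem:tent} gives $\|\cA(n)\|_{p'}\lesssim\|\cN v\|_{p'}$. The equations for $v$ and $u$, followed by \eqref{eq:BF}, yield
\begin{align*}
\iint(u-F)h=\cB(u-F,v)=-\cB(F,v)&\lesssim\sum_Q\beta_Q\big(s_Q(v)+n_Q\big)\mu(Q)\\
&\le\|\cA(\beta)\|_p\big(\|\cA(s(v))\|_{p'}+\|\cA(n)\|_{p'}\big).
\end{align*}
By Proposition~\ref{prop:area}(b) and \eqref{eq:v}, this is at most $C\|g\|_p$. Taking the infimum over $g$ proves $(\mathrm R)_p^L$.\qed

\appendix

\section{Area function bounds (Proof of Proposition \ref{prop:area})}\label{sec:app}

\subsection{The Carleson bound}
First let $\bg\in L^2$. By Theorem~\ref{thm:Kato} for $\LP^*$ and duality, $\Theta_s\bg=s\LP^{1/2}e^{-s^2\LP}k$ for some $k$ with $\|k\|_2\lesssim\|\bg\|_2$. The quadratic estimates of \cite{Mc} give
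\[\int_0^\infty\|\Theta_s\bg\|_2^2\,\frac{ds}s\lesssim\|\bg\|_2^2.\]
Since $\Theta_t=(t/s)e^{-(t^2-s^2)\LP}\Theta_s$, the bound \eqref{eq:Gauss} gives $\beta_Q(\bg)\lesssim\inf_Q\cM(\Theta_s\bg)$ for $\kappa\ell(Q)/8<s<\kappa\ell(Q)/4$. Hence $\sum_Q\beta_Q(\bg)^2\mu(Q)\lesssim\|\bg\|_2^2$.

For bounded $\bg$, we apply this to $\bg1_{4B_R}$. For $Q\subset R$, \eqref{eq:Gauss} gives $\beta_Q(\bg1_{X\setminus4B_R})\lesssim\|\bg\|_\infty\ell(Q)/\ell(R)$. Together these prove (a).

\subsection{The $L^p$ bound}
For Lipschitz $f$, write $\beta_Q[f]=\beta_Q(\AP\nabla f)$. Since $\Theta_t(\AP\nabla f)=t\LP e^{-t^2\LP}f$, \eqref{eq:Gauss} gives
\begin{equation}\label{eq:tail}
\beta_Q[f]\lesssim\frac1{\ell(Q)}\sum_{j\ge0}e^{-4^j/C}\fint_{2^jB_Q}|f|.
\end{equation}
Let $g\in L^p$ be a Haj\l asz gradient of $f$. We verify the hypothesis of Lemma~\ref{lem:tent} with $H=\cM g$. Let $E=\{\cM g<\lambda\}$, and let $\sum'$ denote summation over the cubes $Q\subset R$ that meet $E$.

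By \eqref{eq:Haj}, $f$ is $2\lambda$-Lipschitz on $E$. Let $f_\lambda$ be a $2\lambda$-Lipschitz extension of $f|_E$. Part (a) gives $\sum'\beta_Q[f_\lambda]^2\mu(Q)\lesssim\lambda^2\mu(R)$.

For the remainder, \eqref{eq:Haj} gives $|f-f_\lambda|\le(g+3\lambda)\dist(\cdot,E)$ a.e. If $Q$ meets $E$, then $\dist(\cdot,E)\lesssim2^j\ell(Q)$ on $2^jB_Q$. So \eqref{eq:tail} gives $\beta_Q[f-f_\lambda]\lesssim\lambda$. The same distance bound shows that a point $y$ lies in $2^jB_Q$ only for generations with $\ell(Q)\gtrsim2^{-j}\dist(y,E)$. Summing \eqref{eq:tail} over these generations gives
\[\sum\nolimits'\beta_Q[f-f_\lambda]\,\mu(Q)\lesssim\sum_{j\ge0}2^je^{-4^j/C}\int_{2^jB_R}(g+\lambda)\lesssim\lambda\mu(R),\]
where we used that $R$ meets $E$ unless the sum is empty. Hence $\sum'\beta_Q[f]^2\mu(Q)\lesssim\lambda^2\mu(R)$, and Lemma~\ref{lem:tent} proves (b).\qed

\begin{thebibliography}{AHLMT}

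\bibitem[AHLMT]{AHLMT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, Ph. Tchamitchian, \emph{The solution of the Kato square root problem for second order elliptic operators on $\R^n$}, Ann. of Math. 156 (2002).

\bibitem[AMR]{AMR} P. Auscher, A. Morris, A. Ros\'en, \emph{Quadratic estimates for degenerate elliptic systems on manifolds with lower Ricci curvature bounds and boundary value problems}, arXiv preprint (2022).

\bibitem[ARR]{ARR} P. Auscher, A. Ros\'en, D. Rule, \emph{Boundary value problems for degenerate elliptic equations and systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[BEM]{BEM} L. Bandara, A. F. M. ter Elst, A. McIntosh, \emph{Square roots of perturbed subelliptic operators on Lie groups}, Studia Math. 216 (2013).

\bibitem[BM]{BM} L. Bandara, A. McIntosh, \emph{The Kato square root problem on vector bundles with generalised bounded geometry}, J. Geom. Anal. 26 (2016).

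\bibitem[BB]{BB} A. Bj\"orn, J. Bj\"orn, \emph{Nonlinear Potential Theory on Metric Spaces}, European Mathematical Society, 2011.

\bibitem[CFMS]{CFMS} L. Caffarelli, E. Fabes, S. Mortola, S. Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981).

\bibitem[Ch]{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem[CF]{CF} R. Coifman, C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974).

\bibitem[CM]{CM} T. Colding, W. Minicozzi, \emph{Harmonic functions on manifolds}, Ann. of Math. 146 (1997).

\bibitem[CR]{CR} D. Cruz-Uribe, C. Rios, \emph{The Kato problem for operators with weighted ellipticity}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[FKS]{FKS} E. Fabes, C. Kenig, R. Serapioni, \emph{The local regularity of solutions of degenerate elliptic equations}, Comm. Partial Differential Equations 7 (1982).

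\bibitem[HaK]{HaK} P. Haj\l asz, P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).

\bibitem[HKMP1]{HKMP1} S. Hofmann, C. Kenig, S. Mayboroda, J. Pipher, \emph{Square function/non-tangential maximal function estimates and the Dirichlet problem for non-symmetric elliptic operators}, J. Amer. Math. Soc. 28 (2015).

\bibitem[H{}KMP2]{HKMP2} S. Hofmann, C. Kenig, S. Mayboroda, J. Pipher, \emph{The regularity problem for second order elliptic operators with complex-valued bounded measurable coefficients}, Math. Ann. 361 (2015).

\bibitem[HLM]{HLM} S. Hofmann, P. Le, A. Morris, \emph{Carleson measure estimates and the Dirichlet problem for degenerate elliptic equations}, Anal. PDE 12 (2019).

\bibitem[HyK]{HyK} T. Hyt\"onen, A. Kairema, \emph{Systems of dyadic cubes in a doubling metric space}, Colloq. Math. 126 (2012).

\bibitem[JK]{JK} D. Jerison, C. Kenig, \emph{The Dirichlet problem in non-smooth domains}, Ann. of Math. 113 (1981).

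\bibitem[KZ]{KZ} S. Keith, X. Zhong, \emph{The Poincar\'e inequality is an open ended condition}, Ann. of Math. 167 (2008).

\bibitem[KKiPT]{KKiPT} C. Kenig, B. Kirchheim, J. Pipher, T. Toro, \emph{Square functions and the $A_\infty$ property of elliptic measures}, J. Geom. Anal. 26 (2016).

\bibitem[KKoPT]{KKoPT} C. Kenig, H. Koch, J. Pipher, T. Toro, \emph{A new approach to absolute continuity of elliptic measure, with applications to non-symmetric equations}, Adv. Math. 153 (2000).

\bibitem[KP]{KP} C. Kenig, J. Pipher, \emph{The Neumann problem for elliptic equations with non-smooth coefficients}, Invent. Math. 113 (1993).

\bibitem[K]{K} B. Kleiner, \emph{A new proof of Gromov's theorem on groups of polynomial growth}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Ma]{Ma} L. Mand\^o, \emph{Solvability of the Poisson-Dirichlet problem in domains with boundaries of mixed dimension}, arXiv:2608.03373.

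\bibitem[Mc]{Mc} A. McIntosh, \emph{Operators which have an $H_\infty$ functional calculus}, Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986).

\bibitem[Mo]{Mo} M. Mourgoglou, \emph{On the $L^p$-Neumann problem for divergence form elliptic equations in the upper half-space}, arXiv:2611.24808.

\bibitem[MPT]{MPT} M. Mourgoglou, B. Poggi, X. Tolsa, \emph{Solvability of the Poisson-Dirichlet problem with interior data in $L^{p'}$-Carleson spaces and its applications to the $L^p$-regularity problem}, J. Eur. Math. Soc. (2025).

\bibitem[PPU]{PPU} M. Pasquariello, J. Pipher, M. Ulmer, \emph{The $L^p$ regularity problem for elliptic operators with transversally independent coefficients and BMO antisymmetric part}, arXiv:2611.41677.

\bibitem[Si]{Si} A. Sikora, \emph{Riesz transform, Gaussian bounds and the method of wave equation}, Math. Z. 247 (2004).

\bibitem[St]{St} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces II. Upper Gaussian estimates for the fundamental solutions of parabolic equations}, Osaka J. Math. 32 (1995).

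\bibitem[U]{U} M. Ulmer, \emph{Equivalence between solvability of the Dirichlet and Regularity problem under a mixed $L^1$-$L^\infty$ condition on $\partial_tA$}, arXiv:2509.10328.

\end{thebibliography}

\end{document}
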